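\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\w}[1]{\langle #1\rangle}
\newcommand{\fin}{f^{\rm in}}
\newcommand{\sfL}{\mathsf L}
\newcommand{\sfK}{\mathsf K}
\allowdisplaybreaks

\begin{document}

\title{From reacting hard spheres to nonlinear reaction-diffusion systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A gas of hard spheres on the three-dimensional torus is considered, in which sufficiently energetic collisions trigger reversible bimolecular reactions with exchange of mass and heat. The dynamics is deterministic and conserves energy. For reactants diluted in an inert gas of hard spheres, the empirical concentrations are shown to converge to the solution of the reaction-diffusion system with mass action kinetics and Arrhenius rate constants. The result holds for smooth initial concentrations of any size and on arbitrary time intervals. The main step is a derivation of the reactive Boltzmann equation beyond Lanford's time. It rests on a new argument, which propagates the ratio of the phase space densities with and without an additional particle.
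\end{abstract}

\section{Introduction}

The subject of this work is the derivation of the equations of chemical kinetics from mechanics. The microscopic model consists of small spheres of several species, which move freely and collide. A collision is elastic unless its energy exceeds a barrier, in which case the partners react and the heat of reaction is added to, or taken from, their kinetic energy. Only the initial configuration is random. We prove that the concentrations of reactants diluted in an inert species converge to the solution of a reaction-diffusion system. For the single reaction $1+2\rightleftharpoons 3+4$ it reads
\[
 \partial_t\rho_a-D_a\Delta\rho_a=\pm\,(k_{34}\rho_3\rho_4-k_{12}\rho_1\rho_2)\,,\qquad a=1,\dots,4\,,
\]
with the upper sign for $a=1,2$. All coefficients are determined by the collision rule, and neither the data nor the time interval have to be small (Theorem \ref{thm:macro}). To our knowledge, a nonlinear reaction-diffusion system has not been obtained from deterministic particle dynamics before.

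Derivations from stochastic particle systems are classical (see, e.g., \cite{DFL}). The passage from reactive Boltzmann equations to reaction-diffusion systems has been carried out formally in \cite{BD,AGS}, with a proof for a linear case in \cite{BD}. A nonlinear limit has been justified by Favre, Pirner, and Schmeiser \cite{FPS} for a generation-recombination model related to \cite{NS}. There the background and the reservoir for pair generation are prescribed, the reaction rates do not depend on the velocities, and a maximum principle is available. The connection between nonlinear kinetic and macroscopic models of reacting mixtures, put forward as a goal in \cite{FPS}, is established here for the full reactive Boltzmann system with a self-consistent background, and this system is in turn derived from the particles.

The second of these tasks is by far the harder one. Lanford's derivation of the Boltzmann equation \cite{Lan} covers a fraction of a mean free time, whereas diffusion needs an unbounded number of collisions per particle. The heat equation has been reached in \cite{BGS} for a tagged particle, using domination by the equilibrium measure. Such a bound is not available away from chemical equilibrium. Deng, Hani, and Ma \cite{DHM1,DHM2} have removed the restriction on time for elastic hard spheres and have derived fluid equations, and extensions to interaction potentials are given in \cite{DJW,OAI}. These results concern one species without reactions. Theorem \ref{thm:kin} below derives the reactive Boltzmann equation for as long as $\sup_x f$ has a bounded Gaussian moment.

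As in \cite{DHM1}, time is divided into short layers. However, no collision histories are carried across the layers, and neither bounds on the number of collisions nor quantitative recollision estimates are needed. The object which is propagated is the Papangelou intensity \cite{Pap,NZ}, i.e., the conditional density for finding a particle given all the others. It stays random in the limit, but its values at different points become independent. This implies that ill-behaved particles hit the remaining ones at a rate proportional to their own density, so that the Gronwall lemma keeps this density at zero. Within a layer we use dynamical clusters \cite{Sin} with tree bounds as in \cite{BGSS}, and an induction in the spirit of \cite{KP}. In contrast to \cite{DHM1,DJW}, the method gives no rate of convergence in the diameter. The diameter therefore has to tend to zero first, or sufficiently fast compared to the Knudsen number.

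The particle model and its global solvability are the content of Section 2. The reactive Boltzmann equation is derived in Section 3. In Section 4 it is solved in the diffusive scaling, which leads to the main result.

\section{The particle model -- global existence}

A particle is a sphere of diameter $\eps$ with center $x\in\T^3=\R^3/\mathbb Z^3$ and state $\xi=(a,v)$, consisting of a species $a\in\{0,\dots,I\}$ and a velocity $v\in\R^3$. Species $a$ has mass $m_a>0$ and internal energy $e_a\ge0$. We write $z=(x,\xi)$ and $dz=dx\,d\xi$, where $d\xi$ stands for summation over $a$ and integration with respect to $m_a^3\,dv$. The \emph{weight} of a particle is
\[
 \w z=\w\xi:=1+e_a+\tfrac12m_a|v|^2\,.
\]
A configuration $Z$ is a finite set of particles, with cardinality $|Z|$ and weight $\w Z=\sum_{z\in Z}\w z$. Unions and differences are denoted by $+$ and $-$.

The reaction network is an involution $(a,b)\mapsto(a',b')$ of the ordered pairs of species, which commutes with the exchange of the entries and satisfies $m_{a'}+m_{b'}=m_a+m_b$. Pairs which are not fixed take part in the reaction $a+b\rightleftharpoons a'+b'$. With the reduced masses $m_{ab}=m_am_b/(m_a+m_b)$, we assign to each reaction the constants
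\[
 E^\ddagger\ge\max\{e_a+e_b,\,e_{a'}+e_{b'}\}\,,\qquad m^\ddagger=\min\{m_{ab},m_{a'b'}\}\,.
\]
Particles move freely until two of them, $(x,a,v)$ and $(x_*,b,v_*)$, touch with $x_*=x+\eps n$, $|n|=1$, and $(v-v_*)\cdot n>0$. Let
\[
 P=m_av+m_bv_*\,,\qquad p=m_{ab}(v-v_*)\,,\qquad \mathcal E=\frac{|p|^2}{2m_{ab}}+e_a+e_b\,,
\]
and let $p_\perp$ be the part of $p$ orthogonal to $n$. The species of a reactive pair change to $(a',b')$ if
\begin{equation}\label{barrier}
 \mathcal E-\frac{|p_\perp|^2}{2m^\ddagger}>E^\ddagger\,.
\end{equation}
In every collision the positions and $P$, $p_\perp$, $\mathcal E$ are kept, and $p\cdot n$ becomes negative. This determines the outgoing states $\xi',\xi_*'$. The rule is a time reversible variant of the simple reacting spheres of \cite{Mar,Pol}, and without a change of species it is the elastic reflection. It has the following properties.
\begin{enumerate}
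\item[(R1)] It conserves $\w\xi+\w{\xi_*}$, is symmetric in the two particles, and commutes with rotations and Galilean transformations.
\item[(R2)] For every $n$ it is a bijection from incoming to outgoing pairs, which preserves the measure $|(v-v_*)\cdot n|\,d\xi\,d\xi_*=dP\,dp_\perp\,d\mathcal E$.
\item[(R3)] For almost all collisions the four velocities are distinct. If the incoming (or the outgoing) states are fixed and $n$ varies, then each of the other two velocities has a distribution without atoms.
\end{enumerate}
For (R3), note that $p'$ is not parallel to $p$ if $p_\perp\ne0$, and use rotations about the direction of $p$ (or $p'$).

We set $\mu=\eps^{-2}$ and equip configurations with the measure $dZ=\sum_{N\ge0}\frac{\mu^N}{N!}dz_1\cdots dz_N$. With the same meaning of $dc$, it satisfies the Mecke formula
\begin{equation}\label{mecke}
 \int\sum_{c\subset Z}G(Z-c,c)\,dZ=\iint G(Z,c)\,dZ\,dc\,.
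\end{equation}
Two particles \emph{overlap} if their distance is less than $\eps$.

\begin{thm}[Global dynamics]\label{thm:flow}
For almost every configuration without overlaps the flow $\Phi_t$ is defined for all $t\in\R$, with locally finitely many collisions, all of them binary and nongrazing. It preserves $dZ$.
\end{thm}

\begin{proof}
The argument of \cite{Ale} applies. Fix $|Z|$ and a bound for $\w Z$. Unless two different pairs have distance at most $\eps+C\delta$, which happens on a set of measure $O(\delta^2)$, there is at most one collision within a short time $\delta$. Outside this set and a null set, $\Phi_\delta$ is injective and measure preserving by (R2). In $T/\delta$ steps a set of measure $O(\delta)$ is excluded, and we let $\delta\to0$.
\end{proof}

The \emph{Gibbs law with activity} $g(z)\ge0$ is the probability measure whose density with respect to $dZ$ is proportional to $\prod_{z\in Z}g(z)$ in the absence of overlaps, and zero otherwise. The initial density $F_0$ is that of the Gibbs law with an activity $\fin$. The density at time $t$ is defined pointwise by $F_t(Z)=F_0(\Phi_{-t}Z)$, with the value zero where the backward flow is not defined. The rescaled correlation functions are
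\[
 f^{\eps,k}(t,Y)=\int F_t(Z+Y)\,dZ\,,\qquad Y=(y_1,\dots,y_k)\,.
\]
Obviously $f^{\eps,k}(0)\le(\fin)^{\otimes k}$. By the conservation laws we have at all times
\begin{equation}\label{moments}
 \int f^{\eps,k}\,dy_1\cdots dy_k\le\Big(\int\fin dz\Big)^k,\qquad \frac{\E\w Z}{\mu}\le\int\w z\fin dz\,,\qquad \frac{\E\w Z^2}{\mu^2}\le C\,,
\end{equation}
provided that $\w z^2\fin$ is integrable.

\section{Kinetic limit}

The expected limit as $\eps\to0$ is the reactive Boltzmann equation
\begin{equation}\label{boltz}
 \partial_tf+v\cdot\nabla_xf=Q(f,f)\,,\qquad f(0)=\fin\,,
\end{equation}
where, with $B=((v-v_*)\cdot n)_+$, the collision operator and the collision frequency are given by
\[
 \int Q(f,g)\psi\,d\xi=\int Bf(\xi)g(\xi_*)\big(\psi(\xi')-\psi(\xi)\big)\,dn\,d\xi_*\,d\xi\,,\qquad
 \nu[g]=\int Bg(\xi_*)\,dn\,d\xi_*\,.
\]
We consider a nonnegative distributional solution $f\in C([0,T];L^1)$ and assume that, for some $\beta,C_0>0$,
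\begin{gather}
 \fin\mbox{ is continuous and positive,}\tag{$A_1$}\label{A1}\\
 \int h_t(\xi)e^{9\beta\w\xi}d\xi\le C_0\quad\mbox{for } 0\le t\le T\,,\qquad\mbox{where } h_t(\xi):=\|f(t,\cdot,\xi)\|_{L^\infty(\T^3)}\,.\tag{$A_2$}\label{A2}
\end{gather}
In particular, $\int f\,dz$ and $\int\w zf\,dz$ are conserved.

\begin{thm}[Boltzmann--Grad limit for long times]\label{thm:kin}
Let \eqref{A1}, \eqref{A2} hold. Then $f^{\eps,k}(t)\to f(t)^{\otimes k}$ in $L^1$ as $\eps\to0$, for every $k\ge1$ and $t\in[0,T]$.
\end{thm}

The proof is an induction over time intervals of a small length $\tau$, which depends only on $\beta$, $C_0$, and the masses. Lemmas \ref{lem:tree}--\ref{lem:rep} concern finitely many particles. The induction hypothesis is formulated afterwards, and it is propagated in Lemmas \ref{lem:ins}--\ref{lem:step}.

The symbol $o(1)$ refers to $\eps\to0$, and \emph{almost always} means outside a set of measure $o(1)$. An error is \emph{negligible} if its upper limit as $\eps\to0$ can be made arbitrarily small by choosing the truncation parameters which produce it large enough, later ones depending on earlier ones.

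\begin{lem}\label{lem:tree}
Let $c_0,\dots,c_m$ be configurations and $S=\sum_i\w{c_i}$. The translations of $c_1,\dots,c_m$, for which the collisions in the forward (or backward) flow of $c_0+\dots+c_m$ connect these $m+1$ pieces within time $\tau$, have measure at most
\[
 (C\tau S/\mu)^m\,\w{c_1}\cdots\w{c_m}\,.
\]
This remains true if the collisions of a second flow, in which one particle of $c_0$ is omitted, are counted as well. If $\gamma\in\{\beta,3\beta\}$, if $\varpi$ is a translation invariant measure on configurations with $\int e^{3\gamma\w c}d\varpi\le2C_0$, and if $\tau$ is small enough, then
\begin{equation}\label{treesum}
 \sum_{m\ge0}\frac{\mu^m}{m!}\int\one[c_0,\dots,c_m\mbox{ \rm are connected}]\,e^{\gamma S}\,d\varpi(c_1)\cdots d\varpi(c_m)\le2e^{2\gamma\w{c_0}}\,.
\end{equation}
\end{lem}

\begin{proof}
Call a maximal union of pieces which have already been connected a \emph{group}. Between mergers the groups evolve independently and keep their weights. The relative translations for which two groups $G,G'$ first touch during a time $dr$ have measure at most $C\eps^2\w G\w{G'}\,dr$. We use the relative translations at the $m$ mergers as variables and integrate them, starting with the last one. The ordered times contribute $\tau^m/m!$. The sum of $\prod\w G\w{G'}$ over all sequences of mergers is $m!$ times the sum of $\prod_{\{i,j\}}\w{c_i}\w{c_j}$ over all trees on $\{0,\dots,m\}$, the product being taken over the edges. By Cayley's formula the latter sum is $S^{m-1}\w{c_0}\cdots\w{c_m}$. This gives the first bound. Since $S^m/m!\le\gamma^{-m}e^{\gamma S}$, the $m$th term in \eqref{treesum} is at most $e^{2\gamma\w{c_0}}(CC_0\tau/\gamma^2)^m$.
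\end{proof}

From now on $t\le s\le\min\{t+\tau,T\}$, and for a configuration $c$ at time $t$ we write $f(c)=\prod_{z\in c}f(t,z)$ and $h(c)=\prod_{z\in c}h_t(\xi)$. We call $c$ a \emph{cluster} (at time $s$) if the collisions of its own flow during $[t,s]$ connect all its particles. Its state at time $s$ is $c(s)$, and $\sigma_s$ denotes the restriction of $\mu^{-1}dc$ to clusters. Two trajectories \emph{meet} if their distance is at most $\eps$ at some time, and otherwise they \emph{avoid} each other. Almost every configuration without overlaps splits uniquely into clusters whose trajectories avoid each other. By \eqref{treesum} with $\varpi=h_t\,dz$,
\begin{equation}\label{clbound}
 \int_{z+c\ \rm cluster}h(c)e^{3\beta\w{z+c}}dc\le2e^{6\beta\w z}\,,\qquad \int h(c)e^{3\beta\w c}d\sigma_s(c)\le2C_0\,.
\end{equation}

We also have to describe how the past is changed by a particle $y$ inserted at time $s$. A possibly empty configuration $J$ at time $s$ is \emph{attached} to $y$ if the backward flows of $J$ and of $J+y$ are defined on $[t,s]$, and if their collisions together connect every particle of $J$ to $y$. The states of these two flows at time $t$ are denoted by $J^-$ and $J^+$, and the union of their trajectories by $\Gamma(J,y)$. Integrals in $J$ are over attached configurations. We have
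\begin{equation}\label{atbound}
 \int h(J^-)e^{\beta\w J}dJ\le2e^{2\beta\w y}\,,\qquad\iint h(J^+)e^{\beta\w J}dJ\,dy\le C\,.
\end{equation}
Indeed, if $J^-$ splits into the clusters $c_1,\dots,c_m$, then the pieces $y,c_1(s),\dots,c_m(s)$ are connected by the backward flow of $J+y$. If $J^+$ splits into $c_0,\dots,c_m$ with $y\in c_0(s)$, then $c_0(s)-y,c_1(s),\dots,c_m(s)$ are connected by the backward flow of $J$. In both cases \eqref{treesum} applies with $\gamma=\beta$ and the image of $h\,d\sigma_s$ at time $s$ as $\varpi$. The same computation shows that, on sets of bounded weight, the states $\xi$ of the particles of a cluster, of $J^-$, and (for Lebesgue distributed $y$) of $J^+$ have joint densities bounded uniformly in $\eps$.

A \emph{line} is a trajectory of free motion on $[0,T]$. It is identified with the corresponding particle at the time under consideration. A tuple of lines is \emph{separated} at time $t$ if there is no overlap at time $t$ and no meeting before. A \emph{probe} is a family $\pi=\pi^\eps$ of measures on tuples $Y=(y_1,\dots,y_k)$ of lines, possibly carrying additional marks, which is invariant under simultaneous translations, has uniformly bounded mass and weight $\w Y$, and satisfies
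\[
 \lim_{\delta\to0}\limsup_{\eps\to0}\pi\Big(\min_{i\ne j}|v_i-v_j|<\delta\Big)=0\,.
\]
Probes may be singular measures. Finite sums of probes with different $k$ are treated term by term.

A \emph{growth step} enlarges a probe as follows. For one of its lines $\ell$, choose $r\in[0,T]$, $n\in\mathbb S^2$, and $\xi_*$ of bounded weight with the measure $|(v-v_*)\cdot n|\,dr\,dn\,d\xi_*$, and add the line with state $\xi_*$ and position $\ell(r)+\eps n$ at time $r$. Optionally, add also the two lines obtained from this pair by the collision rule or, for an outgoing pair, by its inverse. The line $\ell$ and the new lines form a \emph{vertex} at time $r$.

\begin{lem}\label{lem:gen}
{\rm(i)} A growth step turns a probe into a probe. Almost always a new line meets only lines of its own vertex, and these only within time $\sqrt\eps$ of the vertex.

{\rm(ii)} Let $y$ be a line of a probe, where $s$ may be one of the marks, and let $J$ be attached to $y$ and distributed according to $\one[\w J\le K]\,dJ$. Almost always the lines of $\Gamma(J,y)$ arise from $y$ by $|J|$ growth steps, whose vertices are the only collisions of the two flows. On this event their distribution is dominated by a finite sum of distributions generated by growth steps. If $y$ is Lebesgue distributed, any line of $\Gamma(J,y)$ can be taken as the starting line. The same holds for clusters, with one flow instead of two.
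\end{lem}

\begin{proof}
(i) By (R1), (R3), the distribution of the relative velocity of two lines of the vertex is dominated by a fixed finite rotation invariant measure without an atom at the origin. Such a measure gives uniformly small mass to thin neighborhoods of straight lines in $\R^3$. In particular the new velocities stay away from the other ones, and we obtain a probe.

Let $\tilde\ell\ne\ell$ be an old line with velocity $\tilde v$. If $|v-\tilde v|\ge\delta$, then the distance between $\ell(r)$ and $\tilde\ell(r)$ exceeds $\eta$, except for times $r$ in a set of measure $C\eta/\delta$. A new line can then meet $\tilde\ell$ only if its velocity is within $C\eps/\eta$ of one of the boundedly many straight lines $\tilde v+\R(\tilde\ell(r)+j-\ell(r))$, $j\in\mathbb Z^3$. Similarly, two lines of the vertex can meet at a time $r'$ with $|r'-r|\ge\sqrt\eps$ only if their relative velocity is within $2\sqrt\eps$ of $\R j$ for a bounded $j\in\mathbb Z^3$. We let $\eps$, $\eta$, $\delta$ tend to zero in this order.

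(ii) Follow the flows backward and form groups as in Lemma \ref{lem:tree}. As long as only merging collisions have occurred, the lines and vertices of a group form a tree. We show by induction that it can be grown from any of its lines. Suppose that it is produced at time $r$ by the contact of a line $\ell$ of one group with a line $\ell_*$ of another. The second group can be grown from $\ell_*$, and on lines touching $\ell$ we have $\mu\,d\ell_*=|(v-v_*)\cdot n|\,dr\,dn\,d\xi_*$. This proves the claim for a starting line in the first group and, by symmetry, in the second. For the two lines produced at time $r$ it follows from (R2), the two groups being grown from $\ell$ and $\ell_*$.

The first nonmerging collision would be a meeting of two lines of such a tree. Two lines of one vertex which occur simultaneously in the same flow either collide at this vertex or separate from it. The meeting is therefore of the kind excluded by (i). The remaining mergers contribute a bounded factor by Lemma \ref{lem:tree}, so that this event has measure $o(1)$.
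\end{proof}

In particular, a cluster of bounded weight almost always has exactly $|c|-1$ collisions and is separated at time $t$.

For a finite union $\Sigma$ of segments of lines, let $\nu(\Sigma)$ be the sum of the integrals $\int\nu[f(r)](\ell(r))\,dr$ over these segments. For a cluster, $\nu(c)$ refers to its trajectory on $[t,s]$. The solution of \eqref{boltz} can be represented by clusters.

\begin{lem}\label{lem:rep}
The function $g^\eps(s)$ defined by
\[
 \int g^\eps(s)\psi\,dz=\int f(c)e^{-\nu(c)}\sum_{z\in c(s)}\psi(z)\,d\sigma_s(c)
\]
converges to $f(s)$ in $L^1(\w z\,dz)$, uniformly in $s$.
\end{lem}

\begin{proof}
In this proof $\|\cdot\|$ is the norm of $L^1(\w z\,dz)$. By \eqref{clbound} and Lemma \ref{lem:gen} it suffices to consider the contribution $g$ of the clusters with $|c|-1$ collisions. Since $h\,d\sigma_s$ is translation invariant, $\int\w\xi^2\sup_xg\,d\xi\le C$. Such clusters are created when two smaller ones touch for the first time, and they are lost at their next collision. Let $Q_\eps$, $\nu_\eps$ be defined as $Q$, $\nu$, but with the collision partner at $x+\eps n$. Differentiation gives
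\begin{gather*}
 \partial_sg+v\cdot\nabla_xg=Q_\eps(g,g)+E_1+E_2\,,\\
 \int E_1\psi\,dz=\int f(c)e^{-\nu(c)}\sum_{z\in c(s)}\psi(z)\sum_{\tilde z\in c(s)}\big(\nu_\eps[g]-\nu[f]\big)(s,\tilde z)\,d\sigma_s(c)\,,
\end{gather*}
with the same restriction on $c$. The term $E_2$ accounts for the lost clusters and for touching pairs of clusters which have met before. Each cluster is lost at most once, and so $\int\|E_2\|\,ds=o(1)$ by Lemma \ref{lem:gen} and \eqref{clbound}. Translation invariance of $h\,d\sigma_s$ and continuity of translations in $L^1$ give $\|E_1\|\le C\|g-f\|+o(1)$ and $\|Q_\eps(f,f)-Q(f,f)\|=o(1)$. Finally, as in \cite{DiB}, symmetrization and (R1) imply
\[
 \int\big(Q_\eps(g,g)-Q_\eps(f,f)\big)\w z\,{\rm sign}(g-f)\,dz\le\int B\,|g-f|(z)\,(g+f)(z_*)\w{z_*}\,dn\,d\xi_*\,dz\,,
\]
which is at most $C\|g-f\|$. Since $g(t)=f(t)$, the Gronwall lemma completes the proof.
\end{proof}

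We now turn to the full system. Let $\Pb$ and $\E$ refer to a configuration $Z$ with density $F_t$, and define the Papangelou intensity and its truncated products by
\[
 \lambda_t(Y|Z)=\frac{F_t(Z+Y)}{F_t(Z)}\,,\qquad\Lambda^A(Y)=\prod_{y\in Y}\min\{\lambda_t(y|Z),A\}\,.
\]
The system is called \emph{chaotic at time} $t$ if the following holds for every probe $\pi$.
\begin{enumerate}
\item[(P1)] $\lim_{A\to\infty}\limsup_{\eps\to0}(\pi\otimes\Pb)\big(\lambda_t(y_i|Z)\notin[1/A,A]\big)=0$ for all $i$.
\item[(P2)] Almost always with respect to $\pi\otimes\Pb$, if $Y$ is separated at time $t$, then $\lambda_t(Y|Z)=\prod_i\lambda_t(y_i|Z)$.
\item[(P3)] $\E\prod_iG_i(\lambda_t(y_i|Z))-\prod_i\E\,G_i(\lambda_t(y_i|Z))\to0$ in $L^1(\pi)$ for bounded continuous $G_i$.
\item[(P4)] $\lim_{A\to\infty}\limsup_{\eps\to0}\int\w z\,|\E\Lambda^A(z)-f(t,z)|\,dz=0$.
\end{enumerate}
By (P1) and the Stone--Weierstrass theorem, (P3) extends to bounded continuous functions of disjoint groups of the variables $\lambda_t(y_i|Z)\in(0,\infty)$. Two further consequences will be used repeatedly. First, by \eqref{moments} the truncated intensities in (P4) exhaust the total weight, whence
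\begin{equation}\label{ui}
 \lim_{A\to\infty}\limsup_{\eps\to0}\iint\w zF_t(Z+z)\,\one[F_t(Z+z)>AF_t(Z)]\,dZ\,dz=0\,.
\end{equation}
Second, if $c$ is a part of a probe whose states $\xi$ have a uniformly bounded joint density, then, in $L^1(\pi)$,
\begin{equation}\label{mean}
 \big(\E\Lambda^A(c)-f(c)\big)_+=o(1)\ \mbox{ for fixed }A\,,\qquad\E\Lambda^A(c)-f(c)\ \mbox{ is negligible.}
\end{equation}
Indeed, (P4) and monotonicity in $A$ give $(\E\Lambda^A(z)-f(t,z))_+\to0$ in $L^1$. By (P3) we may therefore replace $\E\Lambda^A(c)$ by $\prod_{z\in c}\min\{\E\Lambda^A(z),f(t,z)\}$. This falls short of $f(c)$ by at most $\sum_{z\in c}(f(t,z)-\E\Lambda^A(z))_+\,h(c-z)$, which is negligible by translation invariance and (P4).

The next lemma says that an inserted particle cannot be recognized afterwards.

\begin{lem}\label{lem:ins}
Let the system be chaotic at time $t$, and let $\psi\ge0$ be a continuous, compactly supported probability density. If $z$ has density $\psi$ and is independent of $Z$, then the total variation distance between the laws of $Z+z$ and $Z$ tends to zero.
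\end{lem}

\begin{proof}
The density of $Z+z$ is $\mu^{-1}\sum_{z\in Z}\psi(z)F_t(Z-z)\ge X(Z)F_t(Z)$, where
\[
 X(Z)=\frac1\mu\sum_{z\in Z}\psi(z)\min\Big\{A,\frac{F_t(Z-z)}{F_t(Z)}\Big\}\,.
\]
It suffices to show that $\E(X-1)^2$ is negligible. By \eqref{mecke}, $\E X=\int\psi(z)\,\E\min\{A\lambda_t(z|Z),1\}\,dz$, and so $\E X-1$ is negligible by (P1). The diagonal part of $\E X^2$ is $O(1/\mu)$. The remaining part is the integral, with respect to $\psi(z)\psi(y)\,dz\,dy\,dZ$, of a function bounded both by $F_t(Z+z)F_t(Z+y)/F_t(Z+z+y)$ and by $AF_t(Z+y)$. Where the identity in (P2) holds with positive factors, the first bound equals $F_t(Z)$. On the complement the second bound has integral $o(1)$ by (P1), (P2), and \eqref{ui}. Thus $\E X^2\le1+o(1)$.
\end{proof}

Fix $K,A\ge1$. A cluster $c$ in the decomposition of $Z$ at time $s$ is \emph{tame in} $Z$ if
\[
 \w c\le K\qquad\mbox{and}\qquad F_t(Z)\le A^{|c|}F_t(Z-c)\,.
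\]
Otherwise the cluster and its particles are \emph{wild}. Let $W_s$ be the set of wild particles at time $s$, and $w(s)=\mu^{-1}\E\w{W_s}$. For a line $\ell$, let $H(\ell,Z)=1$ if $\ell$ meets the closure of a wild piece of a trajectory during $[t,s]$, and $H(\ell,Z)=0$ otherwise. The status of a particle changes only when its cluster grows, so that it is wild on at most $K+1$ time intervals. Estimating the volume swept out by the wild pieces gives
\begin{equation}\label{sweep}
 \int\E H((x,\xi),Z)\,dx\le C\w\xi\int_t^sw(r)\,dr+o(1)\,.
\end{equation}
The essential point is that a similar bound holds for lines weighted by $\lambda_t$, although $\lambda_t$ is unbounded and might be correlated with the wild particles.

\begin{lem}\label{lem:aim}
Let the system be chaotic at all times in $[0,t]$. There exists $C$, independent of $K$, $A$, $A'$, such that
\[
 \int_{\w\ell\le K}e^{6\beta\w\ell}\,\E\Big[\lambda_t(\ell|Z)\,\one[\lambda_t(\ell|Z)\le A']\,H(\ell,Z)\Big]d\ell\le C\int_t^sw(r)\,dr+o(1)\,.
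\]
\end{lem}

\begin{proof}
If $\ell$ avoids $Z$ during $[0,t]$, then $\lambda_t(\ell|Z)=\fin(\ell(0))\le h_0(\xi)$, and \eqref{sweep}, \eqref{A2} suffice. An overlap at time $t$ gives $\lambda_t=0$. In the remaining case let $r$ be the last time of meeting. At this time $\ell=(x_*-\eps n,\xi)$ is in outgoing contact with a particle $z_*=(x_*,\xi_*)$ of $\Phi_{r-t}Z=Z_0+z_*$. If $y,y_*$ is the corresponding incoming pair, then
\[
 \lambda_t(\ell|Z)=\frac{F_r(Z_0+y+y_*)}{F_r(Z_0+z_*)}\,.
\]
We have $H\le H^+$, where $H^+$ is defined as $H$, but with the distance $2\eps$ and for the line with velocity $v$ through $x_*$ at time $r$. Note that $H^+$ does not depend on $n$. By $d\ell=\eps^2|(v-v_*)\cdot n|\,dr\,dn\,d\xi$ and \eqref{mecke}, the contribution of this case is at most
\[
 \int e^{6\beta\w\xi}|(v-v_*)\cdot n|\,F_r(Z_0+y+y_*)\,\one[F_r(Z_0+y+y_*)\le A'F_r(Z_0+z_*)]\,H^+\,dZ_0\,dn\,d\xi\,dz_*\,dr\,,
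\]
with $0\le r\le t$, $\w\xi\le K$, and outgoing directions $n$.

Because of the indicator function, the parts where $\w{z_*}>R$ or $F_r(Z_0+z_*)>RF_r(Z_0)$ are negligible by \eqref{moments} and \eqref{ui}. Here and below we use chaos at time $r$ and dominated convergence in $r$. On the remaining part $F_r(Z_0+y+y_*)\le A'RF_r(Z_0)$. By (P1), (P2) we can therefore bound it by $F_r(Z_0)\Lambda^{R'}(y+y_*)$, up to a negligible error.

By (R3), the four incoming particles belonging to two independent values of $n$ form a probe. Hence (P3) shows that the variance, with respect to $Z_0$, of
\[
 \int|(v-v_*)\cdot n|\,\Lambda^{R'}(y+y_*)\,dn
\]
tends to zero in $L^1(d\xi\,dz_*)$. Since $H^+\le1$, this average can be replaced by its expectation. By \eqref{mean} it remains to estimate
\[
 \int q(r,\xi,\xi_*)\,F_r(Z_0)\,H^+\,dZ_0\,d\xi\,dz_*\,dr\,,\qquad q:=e^{6\beta\w\xi}\int|(v-v_*)\cdot n|\,h_r(y)h_r(y_*)\,dn\,.
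\]
The function $q$ is independent of $\eps$, and $\int\w\xi q\,d\xi\,d\xi_*\,dr\le C$ by (R1), (R2), \eqref{A2}. Using $H^+\le1$ again, we may assume by approximation that $q$ is continuous with compact support in $\{r<t\}$.

A wild piece $u\mapsto z(u)=(x(u),\xi(u))$ contributes to $H^+$ only if $v$ lies in the tube of radius $2\eps/(u-r)$ around one of the curves $u\mapsto(x(u)+j-x_*)/(u-r)$, $j\in\mathbb Z^3$. The speed of such a curve at the point $v$ is at most $C\w{z(u)}\w\xi/(u-r)$. Consequently
\[
 \int qH^+d\xi\le\frac C\mu\int_t^s\sum_{z\in W_u}\w{z(u)}\,k(u,x(u)-x_*)\,du+o(1)\frac{\w Z}\mu\,,
\]
with the continuous kernel, depending also on $r$ and $\xi_*$,
\[
 k(u,x)=\sum_{a,j}\frac{m_a^3}{(u-r)^3}\,(\w\xi q)\Big|_{\xi=(a,(x+j)/(u-r))}\,,\qquad\int_{\T^3}k(u,x)\,dx=\int\w\xi q\,d\xi\,.
\]
The wild particles are those of $Z=\Phi_{t-r}(Z_0+z_*)$. We approximate $k(u,x-x_*)$ uniformly by finite sums of products $k_1(u,x)\psi(z_*)$. By Lemma \ref{lem:ins} at time $r$ and the second moment bound in \eqref{moments}, $Z$ can then be replaced by a configuration with density $F_t$ independent of $z_*$, with an error $o(1)$. Integration in $x_*$, $\xi_*$, and $r$ completes the proof.
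\end{proof}

\begin{lem}\label{lem:tame}
Let the system be chaotic at all times in $[0,t]$. Then $\limsup_{\eps\to0}w(s)\to0$ as $K,A\to\infty$, uniformly in $s$. Moreover, for every $K$,
\begin{equation}\label{replace}
 \lim_{A\to\infty}\limsup_{\eps\to0}\int_{\w c\le K}\int\one[Z\mbox{ \rm avoids }c]\,\big|F_t(Z+c)-F_t(Z)\Lambda^A(c)\big|\,dZ\,d\sigma_s(c)=0\,.
\end{equation}
\end{lem}

\begin{proof}
Consider the sequence of mergers leading to a wild cluster. Each of its particles is either wild at time $t$ or belongs to a maximal tame subcluster $c_1$. Such a subcluster merges at a time $r\le s$ with a cluster $c_2$, and $c_1+c_2$ is wild. Just before time $r$, $c_2$ is also a cluster of $Z-c_1$. If it is tame in $Z-c_1$, then
\[
 F_t(Z)\le A^{|c_1|}F_t(Z-c_1)\le A^{|c_1+c_2|}F_t(Z-c_1-c_2)\,,
\]
and hence $K<\w{c_1+c_2}\le2K$. Otherwise $H(\ell,Z-c_1)=1$ for a line $\ell$ of the trajectory of $c_1$. With $\hat\lambda(c)=\lambda_t(c|Z)\one[\lambda_t(c|Z)\le A^{|c|}]$, conservation of the weight and \eqref{mecke} give
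\begin{equation}\label{wild}
 w(s)\le w(t)+\int_{K<\w c\le2K}\w c\,\E\hat\lambda(c)\,d\sigma_s+\int_{\w c\le K}\w c\,\E\Big[\hat\lambda(c)\max_\ell H(\ell,Z)\Big]d\sigma_s\,.
\end{equation}
Since $\hat\lambda$ is bounded, Lemma \ref{lem:gen} and (P1), (P2) allow us, with negligible errors, to keep only clusters with $|c|-1$ collisions and to bound $\hat\lambda(c)$ by $\prod_{z\in c}\lambda_t(z|Z)\one[\lambda_t(z|Z)\le A']\le\Lambda^{A'}(c)$. By \eqref{mean} and \eqref{clbound} the first integral is at most $Ce^{-\beta K}+o(1)$.

In the second integral we replace the maximum by the sum over the at most $3|c|$ lines, and we write the resulting measure on pairs $(\ell,c)$ as $d\ell\,\sigma(dc|\ell)$. The pairs for which $\ell$ is an initial line, $\ell\in c$, and the remaining pairs, for which $c-\ell$ just means $c$, are treated separately. In both cases let
\[
 X(\ell,Z)=\int\w c\,\Lambda^{A'}(c-\ell)\,\sigma(dc|\ell)\,,\qquad\overline X(\xi)=\int\w c\,h(c-\ell)\,\sigma(dc|\ell)\,,
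\]
where $\overline X$ is independent of the position of $\ell$. By Lemma \ref{lem:gen}, two clusters grown independently from $\ell$ form a probe. Thus the variance of $X$ tends to zero in $L^1(d\ell)$ by (P3), and \eqref{mean} implies $(X-\overline X)_+\to0$ in $L^1(d\ell\otimes\Pb)$. For noninitial lines, $\int\w\xi\overline X\,d\xi\le C$ by \eqref{clbound}, and we use \eqref{sweep}. For initial lines, $\overline X\le Ce^{6\beta\w\xi}$ by \eqref{clbound}, and we use Lemma \ref{lem:aim}. For the bounded function $\overline w=\limsup_{\eps\to0}w$ we arrive at
\[
 \overline w(s)\le\overline w(t)+Ce^{-\beta K}+C\int_t^s\overline w(r)\,dr\,,
\]
with $C$ independent of $K$ and $A$. By (P4) and \eqref{ui}, $\overline w(t)\to0$ as $K,A\to\infty$. The Gronwall lemma gives the first statement.

For \eqref{replace} we define tameness with large parameters $K_0\ge K$ and $A_0$. Almost always $F_t(Z)\Lambda^A(c)\le F_t(Z+c)$ by (P2), so that the part where $c$ is wild in $Z+c$ contributes at most $w(s)+o(1)$. On the tame part $F_t(Z+c)\le A_0^KF_t(Z)$, and the two densities agree unless the identity in (P2) fails or $\lambda_t(z|Z)>A$ for some $z\in c$. This part is negligible by (P1).
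\end{proof}

We can now compute the probability that a given set of segments is not hit.

\begin{lem}\label{lem:void}
Let the system be chaotic at all times in $[0,t]$. Let each line of a probe $\pi$ be marked with a possibly empty subinterval of $[t,t+\tau]\cap[0,T]$, and let $\Sigma$ be the union of the corresponding segments. If $G\ge0$ is a bounded continuous function of the variables $\lambda_t(y_i|Z)$, then
\[
 \Delta:=\Big|\E\big[G\,\one[Z\mbox{ \rm avoids }\Sigma]\big]-e^{-\nu(\Sigma)}\,\E G\Big|\to0\qquad\mbox{in }L^1(\pi)\,.
\]
With $G=1$ the same is true if $F_t$ is replaced by the Gibbs law with activity $f(t)$.
\end{lem}

\begin{proof}
Let $\|\Sigma\|$ be $\beta/\tau$ times the sum, over the segments, of weight times duration. The trajectory of a cluster satisfies $\|c\|\le\beta\w c$. We prove by induction on $m$ that, for all $\pi$, $\Sigma$, $G$,
\begin{equation}\label{ind}
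 \Delta\le2^{-m}e^{\|\Sigma\|}\,\E G+o(1)\qquad\mbox{in }L^1(\pi)\,.
\end{equation}
This suffices, since $\|\Sigma\|$ is bounded on a probe, and it is trivial for $m=0$.

An overlap at the starting point of a segment has measure $O(\eps)$ by translation invariance. Otherwise we decompose according to the time $s$ of the first meeting, the line $\ell$ which is hit, and the cluster $c$ at time $s$ which hits it. By \eqref{mecke} this leads to the measure $d\varphi_{\ell,s}(c)\,ds$, with
\[
 d\varphi_{\ell,s}(c)=\sum_{z_*\in c(s)}\int B\,\delta(x_*-\ell(s)-\eps n)\,dn\,d\sigma_s(c)\,.
\]
Its average over the translations of $\ell$ is bounded by $C\w\ell\w c\,d\sigma_s$. By Lemma \ref{lem:tame} we can therefore restrict to $\w c\le K$ and replace $F_t(Z+c)$ by $F_t(Z)\Lambda^A(c)$. By Lemma \ref{lem:gen}, adding the lines of $c$ gives a new probe. Almost always $c$ avoids the part $\Sigma_s$ of $\Sigma$ before time $s$, and $c+y_i$ is separated at time $t$ for each $i$. Thus $\lambda_t(y_i|Z+c)=\lambda_t(y_i|Z)$ almost always, by (P1), (P2). Up to a negligible error we obtain
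\[
 \E\big[G\,\one[Z\mbox{ avoids }\Sigma]\big]=\E G-\sum_\ell\iint_{\w c\le K}\E\big[G\Lambda^A(c)\,\one[Z\mbox{ avoids }\Sigma_s\cup c]\big]\,d\varphi_{\ell,s}\,ds\,,
\]
where $s$ runs through the interval of $\ell$.

We apply \eqref{ind} to the new probe and the function $G\Lambda^A(c)$. By (P3) and \eqref{mean}, $\E[G\Lambda^A(c)]$ can be replaced by $f(c)\,\E G$. By Lemma \ref{lem:rep},
\[
 \int f(c)e^{-\nu(c)}d\varphi_{\ell,s}=\nu_\eps[g^\eps(s)](\ell(s))=\nu[f(s)](\ell(s))+o(1)\qquad\mbox{in }L^1(\pi)\,,
\]
and the part $\w c>K$ of this integral is negligible by \eqref{clbound}. The main term is therefore
\[
 \Big(1-\sum_\ell\int e^{-\nu(\Sigma_s)}\,\nu[f(s)](\ell(s))\,ds\Big)\E G=e^{-\nu(\Sigma)}\,\E G\,.
\]
Since $\int h(c)e^{\beta\w c}d\varphi_{\ell,s}\le C\w\ell$, the error coming from \eqref{ind} is at most
\[
 2^{-m}C\sum_\ell\int\w\ell e^{\|\Sigma_s\|}ds\;\E G\le2^{-m}\frac{C\tau}\beta e^{\|\Sigma\|}\,\E G\,.
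\]
This $C$ depends only on $\beta$, $C_0$, and the masses, and the requirement $C\tau/\beta\le1/2$ closes the induction.

For the Gibbs law, adding a cluster which is avoided by $Z$ multiplies the density by $f(c)$. The same proof applies with $f(c)$ instead of $\Lambda^A(c)$ and with \eqref{clbound} instead of Lemma \ref{lem:tame}.
\end{proof}

\begin{lem}\label{lem:step}
If the system is chaotic at all times in $[0,t]$, then it is chaotic at all times $s\le\min\{t+\tau,T\}$.
\end{lem}

\begin{proof}
We first show that the two differences
\begin{equation}\label{total}
 \int_{\w J\le K}f(J^-)e^{-\nu(\Gamma(J,y))}dJ-1\,,\qquad\int_{\w J\le K}f(J^+)e^{-\nu(\Gamma(J,y))}dJ-f(s,y)
\end{equation}
are negligible, the first in $L^1(\pi)$ for every probe with one line, and the second in $L^1_{loc}(dy)$. For this purpose we start the dynamics at time $t$ from the Gibbs law $\tilde\Pb$ with activity $f(t)$. Almost every configuration at time $s$ which does not overlap with $y$ splits uniquely as $Z_0+J$, where $J$ is attached to $y$ and $Z_0$ avoids $\Gamma(J,y)$. By Galilean invariance this holds for every fixed velocity of $y$. Hence
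\[
 \int f(J^-)\,\tilde\Pb(\Gamma(J,y)\mbox{ is avoided})\,dJ=1-O(\eps)\qquad\mbox{in }L^1(\pi)\,,
\]
and the same integral with $f(J^+)$ is the one-particle correlation function at time $s$. Decomposing into clusters instead, we see that this correlation function is given by the formula for $g^\eps(s)$ with $\tilde\Pb(c\mbox{ is avoided})$ in place of $e^{-\nu(c)}$. It converges to $f(s)$ by Lemmas \ref{lem:rep} and \ref{lem:void}. Now \eqref{atbound} and Lemma \ref{lem:void} prove the claim about \eqref{total}.

We return to the true system. Given a probe $Y=(y_1,\dots,y_k)$ at time $s$, attach independently a configuration $J_i$ with $\w{J_i}\le K$ to each $y_i$. By Lemma \ref{lem:gen} the lines of the sets $\Gamma_i=\Gamma(J_i,y_i)$ form a probe, and almost always different $\Gamma_i$ can meet only along the lines $y_i$ themselves. For such $J_1,\dots,J_k$ consider the configurations $Z=Z_0(s)+\sum_iJ_i$, where the trajectory starting from $Z_0$ at time $t$ avoids all $\Gamma_i$. No $Z$ is counted twice, since $J_i$ consists of the particles connected to $y_i$ by the backward flows of $Z$ and $Z+y_i$. Transport to time $t$ gives
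\[
 F_s(Z)=F_t\Big(Z_0+\sum_jJ_j^-\Big)\,,\qquad F_s(Z+y_i)=F_t\Big(Z_0+J_i^++\sum_{j\ne i}J_j^-\Big)\,,
\]
and $F_s(Z+Y)=F_t(Z_0+\sum_jJ_j^+)$ if $Y$ is separated at time $s$. The tuples added to $Z_0$ are almost always separated at time $t$. By (P1), (P2) at time $t$ we thus have, almost always,
\begin{equation}\label{ratio}
 \lambda_s(y_i|Z)=\theta_i:=\frac{\prod_{z\in J_i^+}\lambda_t(z|Z_0)}{\prod_{z\in J_i^-}\lambda_t(z|Z_0)}\,,\qquad\lambda_s(Y|Z)=\prod_i\theta_i\quad\mbox{for separated }Y\,,
\end{equation}
and $F_s(Z)\ge F_t(Z_0)\prod_i\Lambda^A(J_i^-)$. Up to $o(1)$, the joint law of the variables $\lambda_s(y_i|Z)$ therefore dominates the measure which assigns to bounded continuous $G_1,\dots,G_k\ge0$ the value
\begin{multline*}
 \int\E\Big[\one\big[Z_0\mbox{ avoids }\textstyle\bigcup_i\Gamma_i\big]\displaystyle\prod_i\Lambda^A(J_i^-)G_i(\theta_i)\Big]dJ_1\cdots dJ_k\\
 =\prod_i\int_{\w{J_i}\le K}e^{-\nu(\Gamma_i)}\,\E\big[\Lambda^A(J_i^-)G_i(\theta_i)\big]\,dJ_i+o(1)\,.
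\end{multline*}
The equality holds in $L^1(\pi)$ by Lemma \ref{lem:void} and (P3) at time $t$. By \eqref{mean} and \eqref{total}, the total mass of each factor differs from one by a negligible amount. The configurations considered thus carry all of the probability, up to a negligible error. Now (P1) at time $s$ follows from \eqref{ratio} and (P1) at time $t$, (P2) follows from \eqref{ratio}, and (P3) follows from the product form.

For (P4) we take $k=1$ and a Lebesgue distributed $y$ of bounded weight. The same decomposition gives
\[
 \int\min\{F_s(Z+y),A'F_s(Z)\}\,dZ\ge\int_{\w J\le K}e^{-\nu(\Gamma(J,y))}\,\E\min\{\Lambda^A(J^+),A'\Lambda^A(J^-)\}\,dJ-o(1)\,.
\]
For large $A'$ the minimum can be replaced by $\Lambda^A(J^+)$ by (P1). By \eqref{mean} and \eqref{total} the right hand side then equals $f(s,y)$, up to an error which is negligible in $L^1_{loc}$. On the other hand, by \eqref{moments} the integral of the left hand side against $\w y\,dy$ is at most $\int\w yf(s,y)\,dy$. Together these facts give (P4) at time $s$.
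\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:kin}]
At time zero, $\lambda_0(Y|Z)=\prod_i\fin(y_i)$ for separated $Y$, unless $Y$ overlaps with $Z$, which has probability $O(\eps)$. By \eqref{A1} the system is chaotic at time zero, and by Lemma \ref{lem:step} at all times in $[0,T]$. Using the Lebesgue measure on sets of bounded weight as a probe, (P2) gives $f^{\eps,k}(t,Y)\ge\E\Lambda^A(Y)-o(1)$. Thus $(f(t)^{\otimes k}-f^{\eps,k}(t))_+\to0$ in $L^1$ by \eqref{mean}. The first inequality in \eqref{moments} completes the proof.
\end{proof}

\section{Macroscopic limit}

In this section species $0$ is an inert solvent, i.e., all pairs containing it are fixed by the involution. Let $M_a=(2\pi m_a)^{-3/2}e^{-m_a|v|^2/2}$, regarded as a function of $\xi$ supported on species $a$, and let $M=\sum_aM_a$. For a small Knudsen number $\kappa$ and nonnegative $\rho_1^{\rm in},\dots,\rho_I^{\rm in}\in C^\infty(\T^3)$, we choose
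\begin{equation}\label{data}
 \fin=\frac1\kappa M_0+\kappa\sum_{a\ge1}(\rho_a^{\rm in}+\kappa)M_a\,,
\end{equation}
which satisfies \eqref{A1}. During a time of order $1/\kappa$ a reactant has of the order of $\kappa^{-2}$ collisions with the solvent, and of the order of one collision with other reactants.

We split functions of $\xi$ as $u=u_0+u_{\rm r}$ into the solvent part and the reactant part. With $f(t/\kappa)=\kappa^{-1}M_0+u_0(t)+\kappa u_{\rm r}(t)$, equation \eqref{boltz} becomes
\begin{equation}\label{scaled}
 \partial_tu+\frac1\kappa v\cdot\nabla_xu=\frac1{\kappa^2}\sfL u+\frac1\kappa\big(\sfK u+Q(u,u_0)\big)+Q(u,u_{\rm r})\,,
\end{equation}
where $\sfL u=Q(u,M_0)+Q(M_0,u_0)$ and $\sfK u=Q(M_0,u_{\rm r})$. These two operators involve only elastic collisions. The following facts in $L^2(d\xi/M)$ are known from the theory of hard sphere mixtures \cite{BGPS,Ber}. The operators $\sfL+\nu_0$ and $\sfK$ are compact, where $\nu_0=\nu[M_0]$ is comparable to $1+|v|$. The operator $\sfL$ is self-adjoint and nonpositive, and its null space is spanned by $M_0,\dots,M_I$, $vM_0$, and $|v|^2M_0$.

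Let $(\cdot,\cdot)$ and $\|\cdot\|$ be the scalar product and the norm of $H^2(\T^3;L^2(d\xi/M))$, let $\|u\|_\nu=\|\sqrt{\nu_0}\,u\|$, and let $u^\perp$ be the part of $u$ orthogonal to the null space of $\sfL$. The above facts and $\sfK M_a=0$ imply
\begin{equation}\label{gap}
 -(\sfL u,u)\ge c\|u^\perp\|_\nu^2\,,\qquad\|\sfK u\|\le C\|u^\perp\|\,,\qquad\|u\|_\nu\le C\|u\|+\|u^\perp\|_\nu\,.
\end{equation}

The diffusivities and the rate constants of the reactive pairs are defined by
\[
 D_a=-\frac13\int v\cdot\sfL^{-1}(vM_a)\,d\xi>0\,,\qquad k_{ab}=\sqrt{8\pi}\,\frac{m^\ddagger}{m_{ab}^{3/2}}\,e^{-(E^\ddagger-e_a-e_b)}\,,
\]
and $k_{ab}=0$ for the other pairs. The second formula is the Arrhenius law at temperature one. Using the variables in (R2), one checks that $k_{ab}$ is the integral of $BM_a(\xi)M_b(\xi_*)$ over the collisions satisfying \eqref{barrier}. The macroscopic system is
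\begin{equation}\label{RD}
 \partial_t\rho_a-D_a\Delta\rho_a=\sum_{b\ge1}\big(k_{a'b'}\rho_{a'}\rho_{b'}-k_{ab}\rho_a\rho_b\big)\,,\qquad\rho_a(0)=\rho_a^{\rm in}\,,\qquad a=1,\dots,I\,.
\end{equation}
Its right hand sides are quadratic and quasi-positive, and their sum vanishes. For such systems on $\R^3$, bounded nonnegative data give a unique global classical solution, bounded on bounded time intervals (\cite{Kan} and \cite[Theorem 1.1]{FMT}). In our case it is periodic and smooth up to $t=0$.

The necessary uniform bounds are obtained by an energy estimate of the type used in \cite{Guo}.

\begin{lem}\label{lem:pde}
For every $T>0$ there exist $C,\kappa_0>0$ such that for $\kappa\le\kappa_0$ the problem \eqref{boltz}, \eqref{data} has a nonnegative solution on $[0,T/\kappa]$ with
\[
 \sup_{0\le t\le T}\Big\|u(t)-\sum_{a\ge1}\rho_a(t)M_a\Big\|\le C\kappa\,.
\]
It satisfies \eqref{A2} on this interval, with $C_0$ depending on $\kappa$.
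\end{lem}

\begin{proof}
By (R1), $M(\xi)M(\xi_*)$ and $M(\xi')M(\xi_*')$ are comparable. The Cauchy--Schwarz inequality, (R2), and the product estimate in $H^2(\T^3)$ give
\begin{equation}\label{tri}
 |(Q(u,\tilde u),\phi)|\le C\big(\|u\|_\nu\|\tilde u\|+\|u\|\,\|\tilde u\|_\nu\big)\|\phi\|_\nu\,,
\end{equation}
and this holds separately for the gain part $Q^+$ and the loss part.

Local solutions are constructed by the iteration
\[
 (\partial_t+v\cdot\nabla_x+\nu[f^n])f^{n+1}=Q^+(f^n,f^n)\,,
\]
which preserves nonnegativity. In terms of $g^n=\kappa f^n-M_0$ it reads
\[
 \kappa(\partial_t+v\cdot\nabla_x)g^{n+1}+\nu_0g^{n+1}=(\sfL+\nu_0+\sfK)g^n+Q^+(g^n,g^n)-\nu[g^n]g^{n+1}\,.
\]
By \eqref{tri} it converges in the norm $\sup_t\|g\|+(\kappa^{-1}\int\|g\|_\nu^2dt)^{1/2}$ on a time interval of length $c\kappa$, if initially $\|g\|$ is below a constant independent of $\kappa$. Since $g=\kappa u_0+\kappa^2u_{\rm r}$, the solution can be continued, for small $\kappa$, as long as $\|u\|$ stays below a fixed bound.

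We compare $u$ with $U=U^0+\kappa U^1$, where
\[
 U^0=\sum_{a\ge1}\rho_aM_a\,,\qquad U^1=\sfL^{-1}(v\cdot\nabla_xU^0)-\rho M_0\,,\qquad\rho=\sum_{a\ge1}\rho_a\,.
\]
The last term in $U^1$ keeps the total pressure constant. When $U$ is substituted in \eqref{scaled}, the terms of orders $\kappa^{-2}$ and $\kappa^{-1}$ cancel. Since $Q(U^0,M_0)=0$, the residual is $\mathcal R^0+\kappa\mathcal R^1$ with
\[
 \mathcal R^0=\partial_tU^0+v\cdot\nabla_xU^1-\sfK U^1-Q(U^0,U^0)\,,\qquad|(\mathcal R^i,\phi)|\le C\|\phi\|_\nu\,,\quad i=0,1\,.
\]
We claim that $\mathcal R^0$ is orthogonal to the null space of $\sfL$. For the reactants this is \eqref{RD}. The solvent part is $-v\cdot\nabla_x\rho\,M_0-\sfK U^1$. It is odd in $v$, and so it carries neither mass nor energy. By conservation of momentum in elastic collisions, the momentum of $\sfK U^1$ is opposite to that of $\sfL U^1=v\cdot\nabla_xU^0$, which is $\nabla_x\rho$. Hence the momentum of the solvent part vanishes, too.

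Also $Q(u,u_0)$ is orthogonal to the null space of $\sfL$, for every $u$. As long as the remainder $r=u-U$ satisfies $\|r\|\le1$, we therefore obtain from \eqref{gap} and \eqref{tri}
\[
 \frac12\frac d{dt}\|r\|^2+\frac c{\kappa^2}\|r^\perp\|_\nu^2\le\frac C\kappa\|r\|_\nu\|r^\perp\|_\nu+C\|r\|_\nu^2+C\|r^\perp\|_\nu+C\kappa\|r\|_\nu\,.
\]
For small $\kappa$, the last inequality in \eqref{gap} and the Young inequality lead to $\frac d{dt}\|r\|^2\le C(\|r\|^2+\kappa^2)$. Since $\|r(0)\|\le C\kappa$, it follows that $\|r\|\le C\kappa<1$ on all of $[0,T]$. Finally, \eqref{A2} with $9\beta<1/2$ is a consequence of the embedding $H^2(\T^3)\subset L^\infty(\T^3)$ and of the Cauchy--Schwarz inequality in $\xi$.
\end{proof}

\begin{thm}[Macroscopic limit]\label{thm:macro}
Let the reacting spheres of Section 2, with inert species $0$, be initially distributed according to the Gibbs law with activity \eqref{data}. Define the empirical concentrations
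\[
 \rho_a^{\eps,\kappa}(t)=\frac{\eps^2}\kappa\sum_{(x,a,v)\in\Phi_{t/\kappa}Z}\delta_x\,,\qquad a=1,\dots,I\,,
\]
and let $(\rho_1,\dots,\rho_I)$ solve the reaction-diffusion system \eqref{RD}. For every $T>0$ there exist $C,\kappa_0>0$ such that
\[
 \limsup_{\eps\to0}\ \E\,\Big|\int_{\T^3}\psi\,d\rho_a^{\eps,\kappa}(t)-\int_{\T^3}\psi\,\rho_a(t)\,dx\Big|\le C\kappa\,\|\psi\|_{L^\infty}
\]
for all $\kappa\le\kappa_0$, $t\in[0,T]$, $\psi\in C(\T^3)$, and $a=1,\dots,I$. Moreover, there exists a function $\eps_0(\kappa)>0$ such that, for every $\psi$, this expectation tends to zero in $L^1_{loc}([0,\infty);dt)$ whenever $\kappa\to0$ and $\eps\le\eps_0(\kappa)$.
\end{thm}

\begin{proof}
Fix $\kappa\le\kappa_0$. By Lemma \ref{lem:pde}, Theorem \ref{thm:kin} applies on $[0,T/\kappa]$. The cases $k=1,2$ show that the expectation of $\int\psi\,d\rho_a^{\eps,\kappa}(t)$ converges to the integral of $\psi u(t)$ over the particles of species $a$, and that its variance tends to zero. By Lemma \ref{lem:pde} this integral differs from $\int\psi\rho_a(t)\,dx$ by at most $C\kappa\|\psi\|_{L^\infty}$.

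Since the number of reactants is conserved, the expected mass of $\rho_a^{\eps,\kappa}(t)$ is bounded uniformly in $\eps$, $\kappa$, and $t$. The last statement now follows by dominated convergence in $t$ and a diagonal argument over $T\in\mathbb N$ and a countable dense set of functions $\psi$.
\end{proof}

\end{document}
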